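\documentclass[12pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The mobility edge of the Das Sarma--He--Xie model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the discrete Schr\"odinger operator on $\Z$ with the slowly varying potential $\lambda\cos(\alpha|n|^\nu+\theta)$, where $0<\nu<1$. Das Sarma, He and Xie predicted in 1988 that its states are exponentially localized for $|E|>2-\lambda$. We prove this, with the predicted localization length and without averaging over a boundary condition, for all $\lambda,\alpha>0$, all $\theta$, and all $\nu$ outside a set of Hausdorff dimension zero. For $\lambda\le2$ one may instead fix $\nu$ and exclude a zero-dimensional set of phases $\theta$. We also prove dynamical localization, and localization near the spectral edges for the same potential on $\Z^d$ at every coupling.
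\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda,\alpha>0$, $\theta\in\R$ and $0<\nu<1$. On $\ell^2(\Z^d)$ we consider the operator $H=-\Delta+V$, where
\[
(\Delta u)(n)=\sum_{|m-n|=1}u(m),\qquad V(n)=\lambda\cos(\alpha|n|^\nu+\theta),
\]
and $|n|$ is the Euclidean norm. The potential is close to any prescribed value in $[-\lambda,\lambda]$ on arbitrarily large cubes, so the spectrum of $H$ is $[-2d-\lambda,2d+\lambda]$. An energy that separates an interval of absolutely continuous spectrum from an interval of dense pure point spectrum is called a \emph{mobility edge}.

For $d=1$, potentials of this kind were studied by Griniasty and Fishman \cite{GF}, Thouless \cite{Th}, and Das Sarma, He and Xie \cite{DHX1,DHX2}. On the basis of semiclassical arguments and numerical work, the last three authors predicted that the states with $|E|<2-\lambda$ are extended, and that those with $|E|>2-\lambda$ decay exponentially at the rate
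\[
\gamma(E)=\frac1{2\pi}\int_0^{2\pi}\arcosh\max\Bigl(1,\frac{|E-\lambda\cos t|}2\Bigr)\,dt .
\]
The model has become a standard example of a mobility edge in one dimension.

The first half of the prediction is a theorem of Stolz \cite{St1}: the spectrum is purely absolutely continuous for $|E|<2-\lambda$. For the second half, the barrier method of Kirsch, Molchanov and Pastur \cite{KMP} and of Stolz \cite{St1,St2} gives pure point spectrum on the half-line for \emph{almost every boundary condition}. Simon and Zhu \cite{SZ} computed the Lyapunov exponent of the continuum analogue, and obtained exponential decay in the same sense.

These results do not decide whether $H$ itself is localized. It splits into two half-line operators whose boundary conditions are prescribed, and by \cite{Go,dRMS} a dense $G_\delta$ set of boundary conditions gives no eigenvalues in the interior of the essential spectrum. The parameters $\alpha$, $\nu$ and $\theta$ act on the whole potential, and not monotonically, so spectral averaging does not apply to them. To our knowledge, localization for $H$ has not been proved for any choice of the parameters.

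Our first theorem establishes it for all exponents but a very thin set.

\begin{theorem}\label{Th1}
Let $d=1$ and fix $\lambda,\alpha>0$ and $\theta\in\R$. For all $\nu\in(0,1)$ outside a set of Hausdorff dimension zero, $H$ has pure point spectrum in $\{|E|>2-\lambda\}$. Moreover, every eigenfunction $\psi$ with an eigenvalue $E$ in this set, $|E|\ne|\lambda\pm2|$, satisfies
\begin{equation}\label{eq_rate}
\lim_{|n|\to\infty}\frac1{|n|}\log\bigl(|\psi(n)|+|\psi(n+1)|\bigr)=-\gamma(E)<0 .
\end{equation}
\end{theorem}

In the range of couplings where a mobility edge is expected, the exponent can be prescribed, for instance $\nu=1/2$, if we vary the phase.

\begin{theorem}\label{Th2}
Let $d=1$ and fix $0<\lambda\le2$, $\alpha>0$ and $0<\nu<1$. Then the conclusions of Theorem~\ref{Th1} hold for all $\theta$ outside a set of Hausdorff dimension zero.
\end{theorem}

Together with the theorem of Stolz, this gives the predicted transition.

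\begin{corollary}
Let $d=1$ and $0<\lambda<2$, and let the parameters be as in Theorem~\ref{Th1} or Theorem~\ref{Th2}. Then $H$ has no singular continuous spectrum, and $\pm(2-\lambda)$ are mobility edges.
\end{corollary}

The proof of pure point spectrum makes no use of transfer matrices, and it works in every dimension. Put
\[
\cE_-=\bigl(-2d-\lambda,\,-2d+2-|\lambda-2|\bigr),\qquad \cE_+=-\cE_-,\qquad \cE_0=\{E:|E|<\lambda-2d\},
\]
and $\cE=\cE_-\cup\cE_0\cup\cE_+$. If $\lambda\le2$, then $\cE=\{2d-\lambda<|E|<2d+\lambda\}$. If $d=1$, then $\cE$ consists of the points of the spectrum with $|E|>2-\lambda$ and $|E|\neq|\lambda\pm2|$.

\begin{theorem}\label{Th3}
Let $d\ge1$ and fix $\lambda,\alpha>0$ and $\theta\in\R$. For all $\nu\in(0,1)$ outside a set of Hausdorff dimension zero, $H$ has pure point spectrum in $\cE$, with exponentially decaying eigenfunctions.
\end{theorem}

Exponential decay of the eigenfunctions does not in general keep the moments of a wave packet bounded. Here they are bounded.

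\begin{theorem}\label{Th4}
The exceptional sets in Theorems~\ref{Th1}, \ref{Th2} and~\ref{Th3} can be chosen so that, for all other parameters,
\[
\sup_{t\in\R}\norm{\,|n|^q\,e^{-itH}\one_J(H)f}<\infty
\]
for every compact $J\subset\cE$, every $q>0$ and every finitely supported $f$.
\end{theorem}

We do not exhibit an explicit non-exceptional parameter. We also make no claim about $\nu>1$, or about energies outside $\cE$ when $d\ge2$.

As in the quasi-periodic theory of Bourgain and Goldstein \cite{BG}, the task is to remove the parameters for which a state near the origin resonates with a distant one. We have no information on how the energies of the states near the origin depend on the parameter, and the argument needs none. For most parameters, all approximate eigenvectors of the same energy have almost the same \emph{velocity}, that is, the same Hellmann--Feynman derivative. On the other hand, a virial identity shows that the velocity in a distant potential well is non-zero and tends either to $0$ or to $\infty$. Hence a given energy resonates with only finitely many wells. The use of a perturbation of infinite rank to obtain point spectrum goes back to Howland \cite{Ho}. The virial identity is a lattice version of the classical one.

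\subsection{Plan of the paper}
Section~\ref{sec_3} contains the two statements about velocities and the proof of Theorem~\ref{Th3}. The parameters $\nu$ and $\theta$ are treated there side by side. In Section~\ref{sec_12} we determine the rate of decay in dimension one, which gives Theorems~\ref{Th1} and~\ref{Th2}. Theorem~\ref{Th4} is proved in Section~\ref{sec_4}.

\subsection{Notation and standard results}
We write $\varphi(x)=\alpha|x|^\nu+\theta$, so that $V=\lambda\cos\varphi$ is defined on $\R^d$. Norms and inner products are those of $\ell^2$. Since $H$ is real, we work with real vectors and real solutions. The Fourier transform is normalized by $u(n)=\int\hat u(k)e^{ik\cdot n}\,dk$, where $dk$ is the uniform probability measure on $[-\pi,\pi]^d$.

The symbols $O$, $\ll$ and $\asymp$ have their usual meaning, and $O(r^{-\infty})$ means $O_A(r^{-A})$ for every $A$. The letters $c,C$ denote positive constants.

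\emph{Standard results.} For almost every $E$ with respect to the spectral measure of $H$, the equation $H\psi=E\psi$ has a non-zero polynomially bounded solution \cite[Section~7]{Ki}. Thus $H$ has pure point spectrum in a set $J$ if all such solutions with $E\in J$ lie in $\ell^2$. By Fej\'er's theorem \cite[Chapter~1]{KN}, the sequence $\beta n^\nu+\theta$ is uniformly distributed modulo $2\pi$ for every $\beta>0$.

Finally, let $x_j\ge0$ be polynomially bounded in $j$ and let $0\le q_j\le1/2$. Then
\begin{equation}\label{eq_dich}
x_j\le\max\bigl(q_jx_{j-1},\tfrac12x_{j+1}\bigr)\ \text{ for all }j>b
\quad\Longrightarrow\quad
x_j\le q_jx_{j-1}\ \text{ for all }j>b .
\end{equation}
Indeed, if the conclusion fails at $j$, then $0<x_j\le x_{j+1}/2$. It then fails at $j+1$ too, and the sequence grows exponentially.

\section{Proof of Theorem~\ref{Th3}}\label{sec_3}

Let $p$ be one of the parameters $\nu,\theta$, all the others being fixed. The \emph{velocity} of a finitely supported unit vector $u$ is
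\[
v(u)=\sum_n\partial_pV(n)\,u(n)^2 .
\]

\subsection{Approximate eigenvectors of the same energy}

We begin with a lemma on matrices. It requires no separation of the eigenvalues.

\begin{lemma}\label{le_cover}
Let $A(p)$ be a $C^2$ family of real symmetric $L\times L$ matrices on a compact interval $I$, with $\norm{A''(p)}\le M$, where $M>0$. Let $\eta,\sigma>0$. Let $Y$ be the set of those $p\in I$ for which there is a unit vector $u$ with
\[
\norm{A(p)u}\le\eta,\qquad|\ip{A'(p)u}u|\ge\sigma .
\]
Then $Y$ is covered by at most $L(1+4LM|I|/\sigma)$ intervals of length $16L\eta/\sigma$.
\end{lemma}

\begin{proof}
Put $\ell=\sigma/(4LM)$ and $\delta=8L\eta/\sigma$. It suffices to show that an interval of length $\ell$ cannot contain $L+1$ points $p_0,\dots,p_L\in Y$ with mutual distances at least $\delta$. Suppose that it does. Let $u_0,\dots,u_L$ be the corresponding vectors and put $\Gamma=A'(p_0)$. For $i\ne j$ we have
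\begin{gather*}
|\ip{(A(p_i)-A(p_j))u_i}{u_j}|\le2\eta,\\
\norm{A(p_i)-A(p_j)-(p_i-p_j)\Gamma}\le M\ell\,|p_i-p_j| .
\end{gather*}
Therefore
\[
|\ip{\Gamma u_i}{u_j}|\le\frac{2\eta}\delta+M\ell=\frac\sigma{2L},
\qquad\text{whereas}\qquad
|\ip{\Gamma u_i}{u_i}|\ge\sigma-M\ell\ge\frac{3\sigma}4 .
\]
The $(L+1)\times(L+1)$ matrix $(\ip{\Gamma u_i}{u_j})$ is thus strictly diagonally dominant, and hence invertible. But its rank is at most $L$.
\end{proof}

From now on we write $\eta(R)=\exp(-(\log R)^2)$.

\begin{proposition}\label{pr_same}
For every $p$ outside a set $Z$ of Hausdorff dimension zero there is $R_0$ with the following property. Let $R\ge R_0$ and $E\in\R$, and let $u,w$ be unit vectors supported in $\{|n|\le2R\}$ such that
\[
\norm{(H-E)u}\le\eta(R),\qquad\norm{(H-E)w}\le\eta(R).
\]
Then $|v(u)-v(w)|\le R^{-2}$.
\end{proposition}

\begin{proof}
We may restrict $p$ to a compact interval, on which $\partial_p^2V(n)\ll(1+|n|)^3$. Let $Y_N$ be the set of those $p$ for which the assertion fails for some $R\in[N,N+1)$. Let $H_N$ be the compression of $H$ to $\{|n|\le4N\}$, and put
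\[
A(p)=H_N\otimes1-1\otimes H_N=(H_N-E)\otimes1-1\otimes(H_N-E).
\]
If $p\in Y_N$, then the offending vectors $u,w$ satisfy
\[
\norm{A(p)(u\otimes w)}\le2\eta(N),\qquad
|\ip{A'(p)(u\otimes w)}{u\otimes w}|=|v(u)-v(w)|\ge(2N)^{-2}.
\]
By Lemma~\ref{le_cover}, $Y_N$ is covered by $O(N^C)$ intervals of length $O(N^C\eta(N))$. The series $\sum_NN^C(N^C\eta(N))^s$ converges for every $s>0$. Hence $Z=\limsup Y_N$ has dimension zero.
\end{proof}

\subsection{Decomposition into shells}

Multiplication by $(-1)^{n_1+\dots+n_d}$ conjugates $H$ to the negative of the operator with phase $\theta+\pi$. All statements about $\cE_+$ therefore follow from those about $\cE_-$, if we take the union of two exceptional sets.

We fix $p\notin Z$ and a compact interval $J$, and we consider three cases. Each comes with a sequence $t_j$ and a function $\omega$:
\[
\begin{array}{lllll}
\text{(A)}\quad&p=\nu,&J\subset\cE_-,\quad&t_j=2\pi j,\quad&\omega(r)=\log r;\\[2pt]
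\text{(B)}&p=\nu,&J\subset\cE_0,&t_j=\pi j,&\omega(r)=r^\nu\log r;\\[2pt]
\text{(C)}&p=\theta,\ d=1,\quad&J\subset\cE_-,&t_j=2\pi j,&\omega(r)=r^{-\nu}.
\end{array}
\]
All constants below may depend on $d,\lambda,\alpha,\nu,\theta$ and $J$, but not on $E\in J$. For large $j$ define $r_j$ by $\alpha r_j^\nu+\theta=t_j$, and let
\[
S_j=\{n\in\Z^d:r_j\le|n|<r_{j+1}\}.
\]
Then $r_j\asymp j^{1/\nu}$ and $r_{j+1}-r_j\asymp r_j^{1-\nu}$. In particular $r_{j+1}/r_j\to1$.

In each case $|\lambda\cos t_j-E|>2d$ for $E\in J$. So the shells are separated by barriers: there are $\delta,\tau>0$ such that, for large $j$,
\begin{equation}\label{eq_barrier}
|V(n)-E|\ge2d+\delta\qquad\text{whenever}\quad\bigl||n|-r_j\bigr|\le\tau r_j^{1-\nu}.
\end{equation}
We take $\tau$ so small that these sites lie in $S_{j-1}\cup S_j$.

Let $\psi$ be any solution of $H\psi=E\psi$ with $E\in J$, and put
\[
m_j=\norm{\psi\one_{S_j}},\qquad M_j=\norm{\psi\one_{|n|<r_j}} .
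\]
At a site as in \eqref{eq_barrier}, $|\psi(n)|$ is at most $2d/(2d+\delta)$ times the maximum of $|\psi|$ over the neighbours of $n$. If $||n|-r_j|\le1$, we can iterate this bound $\gg r_j^{1-\nu}$ times. The vector $(H-E)(\psi\one_{|n|<r_j})$ involves only the values of $\psi$ at these $O(r_j^d)$ sites. Hence, for a suitable $c_1>0$ and all large $j$,
\begin{equation}\label{eq_ball}
\norm{(H-E)(\psi\one_{|n|<r_j})}\le\varepsilon_j(m_{j-1}+m_j),
\qquad\varepsilon_j=\exp(-c_1r_j^{1-\nu}).
\end{equation}
Using this for $j$ and $j+1$, we obtain
\begin{equation}\label{eq_shell}
\norm{(H-E)(\psi\one_{S_j})}\le4\varepsilon_j\max(m_{j-1},m_j,m_{j+1}).
\end{equation}

\begin{definition}
A \emph{$j$-quasimode} at the energy $E$ is a unit vector $u$, supported in $\{|n|\le2r_j\}$, with $\norm{(H-E)u}\le\eta(r_j)$. The index $j$ is \emph{resonant} for $E$ if there is a $j$-quasimode at $E$ supported in $S_j$.
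\end{definition}

Note that $\eta(r_j)=O(r_j^{-\infty})$, while every positive power of $\varepsilon_j$ is $o(\eta(r_j))$.

\subsection{The velocity in a distant shell}

\begin{proposition}\label{pr_velocity}
Let $j$ be large and let $u$ be a $j$-quasimode at $E\in J$, supported in $S_j$. Then $|v(u)|\asymp\omega(r_j)$.
\end{proposition}

In cases (A) and (C) the function $\partial_pV$ changes sign on $S_j$, and $v(u)$ is what remains after an almost complete cancellation. We compute it by the following virial identity. Write $r=r_j$ and $h=r^{\nu-1}$. Let $D_l$ be the Fourier multiplier $ik_l$ on $[-\pi,\pi]^d$. It is bounded, real and skew-adjoint, and it commutes with $\Delta$.

\begin{lemma}\label{le_virial}
Let $J\subset\cE_-$. There is $k_1<\pi$ such that every $u$ as in Proposition~\ref{pr_velocity} satisfies
\begin{equation}\label{eq_momentum}
\int_{|k|_\infty>k_1}|\hat u(k)|^2\,dk=O(r^{-\infty}).
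\end{equation}
Furthermore, if $X=(X_1,\dots,X_d)$ is a real vector field with $|X|\ll r^2$ at all sites within distance $1$ of $S_j$, then
\begin{equation}\label{eq_virial}
\ip{(X\cdot\nabla V)u}u=\sum_{l=1}^d\ip{[\Delta,X_l]u}{D_lu}+O(r^{-\infty}).
\end{equation}
\end{lemma}

\begin{proof}
We first replace $V$ by a function whose Fourier transform has small support. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[1/2,2]$ and supported in $[1/3,3]$. The derivatives of order $m$ of $\widetilde V(x)=\chi(|x|/r)V(x)$ are $O_m(h^m)$. Let $K$ be a real Schwartz function on $\R^d$ whose Fourier transform is supported in $[-1,1]^d$ and is constant near $0$, with $\int K=1$. Put
\[
s=\sqrt h,\qquad W=\widetilde V*\bigl(s^dK(s\,\cdot)\bigr).
\]
The frequencies of $W$ lie in $[-s,s]^d$. All moments of $K$ of positive order vanish, so Taylor's formula shows that $W-\widetilde V$ and its gradient are $O_m((h/s)^m)$ for every $m$. They are thus $O(r^{-\infty})$, uniformly on $\R^d$. In particular $|W|\le\lambda+o(1)$, and the operator $H'=-\Delta+W$ satisfies
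\[
\zeta:=\norm{(H'-E)u}=O(r^{-\infty}).
\]

Let $P_a$ be the projection onto the frequencies with $|k|_\infty>a$. On $J$ we have $E<4-2d-\lambda$. So there are $k_0\in(0,\pi)$ and $c_0>0$ with
\[
-2\cos k_0-2(d-1)-\lambda-E\ge2c_0\qquad(E\in J).
\]
For $a\ge k_0$ this gives $\ip{(H'-E)P_au}{P_au}\ge c_0\norm{P_au}^2$. Multiplication by $W$ changes $|k|_\infty$ by at most $s$, so that
\[
\ip{(H'-E)(1-P_a)u}{P_au}=\ip{W(P_{a-s}-P_a)u}{P_au}.
\]
It follows that $c_0\norm{P_au}\le2\lambda\norm{(P_{a-s}-P_a)u}+\zeta$. For $y(a)=\norm{P_au}^2$ we get $y(a)\le C(y(a-s)-y(a))+C\zeta^2$, and hence
\[
y(a)\le\frac C{C+1}\,y(a-s)+\zeta^2 .
\]
Starting from $a=k_1=(k_0+\pi)/2$, we may iterate this $\gg1/s$ times. This proves \eqref{eq_momentum}.

The inner products in \eqref{eq_virial} involve only the values of $X$ within distance $1$ of $S_j$, so we may take $X=0$ elsewhere. Put $w=(1-P_{k_1})u$. Then $w$ is real and $\norm{w-u}=O(r^{-\infty})$. Since $k_1+s<\pi$, no frequency of $Ww$ leaves the cube $(-\pi,\pi)^d$, and we have the exact product rule
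\begin{equation}\label{eq_product}
D_l(Ww)=WD_lw+(\partial_lW)w .
\end{equation}
The operator $G=\sum_l(X_lD_l+D_lX_l)$ is real and skew-adjoint, with norm $O(r^2)$. Therefore
\[
\ip{H'w}{Gw}=\ip{(H'-E)w}{Gw}=O(r^{-\infty}).
\]
We compute the two parts of the left-hand side, using \eqref{eq_product} for the second:
\begin{align*}
\ip{-\Delta w}{Gw}&=\sum_l\bigl(\ip{\Delta(X_lw)}{D_lw}-\ip{X_l\Delta w}{D_lw}\bigr)=\sum_l\ip{[\Delta,X_l]w}{D_lw},\\
\ip{Ww}{Gw}&=\sum_l\bigl(\ip{WD_lw}{X_lw}-\ip{D_l(Ww)}{X_lw}\bigr)=-\ip{(X\cdot\nabla W)w}w .
\end{align*}
Replacing $w$ by $u$, and then $W$ by $V$, costs $O(r^{-\infty})$. This gives \eqref{eq_virial}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr_velocity}]
We start with case (B). Here
\[
\partial_\nu V(n)=-\lambda\alpha|n|^\nu\log|n|\,\sin\varphi(n),
\]
and $\sin\varphi$ does not change sign on $S_j$. As $|E|<\lambda-2d$ on $J$, there is $c>0$ such that $|V-E|\ge2d+c$ wherever $|\sin\varphi|\le c$. Since $\norm{(V-E)u}\le2d+o(1)$, the sites with $|\sin\varphi|>c$ carry a proportion $\gg1$ of $\norm u^2$. Thus $|v(u)|\asymp r^\nu\log r$.

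Now let $J\subset\cE_-$, and put
\[
T=2\int\sum_lk_l\sin k_l\,|\hat u(k)|^2\,dk,\qquad\xi=\Bigl(\sum_l\norm{D_lu}^2\Bigr)^{1/2}.
\]
We claim that $T\asymp1$. The upper bound is clear. The integrand is non-negative, and $k\sin k\gg k^2$ for $|k|\le k_1$. So, by \eqref{eq_momentum}, it suffices to show that $\xi\gg1$. Note that
\begin{equation}\label{eq_comm}
([\Delta,X_l]u)(n)=\sum_{|m-n|=1}\bigl(X_l(m)-X_l(n)\bigr)u(m).
\end{equation}
We apply \eqref{eq_virial} with $X=h^{-2}\nabla V$. The differences in \eqref{eq_comm} are then $O(1)$, and $X\cdot\nabla V\asymp\sin^2\varphi$ on $S_j$. Hence
\[
\norm{u\sin\varphi}^2\ll\xi+o(1).
\]
Moreover $\norm{(2d-\Delta)u}\ll\xi$, so that
\[
\norm{(V-2d-E)u}\ll\xi+o(1).
\]
Since $|E+2d|<\lambda$ on $J$, the function $\sin^2t+(\lambda\cos t-2d-E)^2$ has a positive lower bound. The last two estimates thus give $1\ll\xi+\xi^2+o(1)$, and the claim follows.

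In case (A) we take $X(x)=\nu^{-1}x\log|x|$. Then $X\cdot\nabla V=\partial_\nu V$, and near $S_j$
\[
X_l(n\pm e_i)-X_l(n)=\pm\delta_{il}\,\nu^{-1}\log r+O(1),
\]
where $e_1,\dots,e_d$ is the standard basis. The operator $u\mapsto u(\cdot+e_l)-u(\cdot-e_l)$ has the multiplier $2i\sin k_l$. So \eqref{eq_virial} and \eqref{eq_comm} yield
\[
v(u)=\nu^{-1}T\log r+O(1).
\]

In case (C) we take $X(x)=\sgn(x)|x|^{1-\nu}/(\alpha\nu)$. Then $XV'=\partial_\theta V$ and $X'(x)=(1-\nu)|x|^{-\nu}/(\alpha\nu)$. In the same way we find
\[
v(u)=\frac{1-\nu}{\alpha\nu}\,r^{-\nu}\,(T+o(1)).\qedhere
\]
\end{proof}

\subsection{There are finitely many resonances}

We fix an index $j_0$, large enough for the preceding estimates and those below to hold for $j\ge j_0$. It does not depend on $E$ or on the solution considered.

Let $\psi\ne0$ be a polynomially bounded solution at an energy $E\in J$. We call $j$ \emph{calm} if
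\[
M_j>0\qquad\text{and}\qquad M_{j+1}\le\varepsilon_j^{-1/4}M_j .
\]
The sequence $M_j$ is non-decreasing and polynomially bounded, so all large $j$ are calm. Let $a=a(\psi)\ge j_0$ be the least index such that every $j\ge a$ is calm. For $j\ge a$, the normalized truncation $\psi^{[j]}=\psi\one_{|n|<r_j}/M_j$ satisfies
\begin{equation}\label{eq_trunc}
\norm{(H-E)\psi^{[j]}}\le2\varepsilon_j^{3/4}
\end{equation}
by \eqref{eq_ball}. In particular it is both a $j$-quasimode and a $(j-1)$-quasimode.

\begin{lemma}\label{le_limit}
There is a real number $v_\infty(\psi)$ such that
\begin{align}
v(\psi^{[j]})&=v_\infty(\psi)+O(1/r_j)&&\text{for all }j\ge a,\label{eq_limit}\\
|v_\infty(\psi)|&\asymp\omega(r_j)&&\text{for all resonant }j\ge\max(a-1,j_0).\label{eq_match}
\end{align}
The implied constants do not depend on $\psi$.
\end{lemma}

\begin{proof}
For $j\ge a$ the vectors $\psi^{[j]}$ and $\psi^{[j+1]}$ are $j$-quasimodes. By Proposition~\ref{pr_same}, their velocities differ by at most $r_j^{-2}$. Since $\sum_{i\ge j}r_i^{-2}\ll r_j^{\nu-2}$, we obtain \eqref{eq_limit}.

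Let $j\ge\max(a-1,j_0)$ and let $u$ be a $j$-quasimode supported in $S_j$. Applying Proposition~\ref{pr_same} to $u$ and $\psi^{[j+1]}$, we get $v(u)=v_\infty(\psi)+O(1/r_j)$. In all three cases $1/r=o(\omega(r))$. So \eqref{eq_match} follows from Proposition~\ref{pr_velocity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th3}]
The function $\omega$ is positive and tends to $0$ or to $\infty$. By \eqref{eq_match}, only finitely many indices are resonant for $E$. Let $b=b(\psi)$ be the largest resonant index $\ge j_0$, or $b=j_0$ if there is none.

If $j\ge j_0$ is not resonant, then the left-hand side of \eqref{eq_shell} is at least $\eta(r_j)m_j$. Consequently
\begin{equation}\label{eq_nonres}
m_j\le\varepsilon_j^{7/8}\max(m_{j-1},m_{j+1}).
\end{equation}
By \eqref{eq_dich} we conclude that
\begin{equation}\label{eq_decay}
m_j\le\varepsilon_j^{7/8}m_{j-1}\qquad(j>b).
\end{equation}
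Since $\sum_{b<i\le j}r_i^{1-\nu}\gg r_{j+1}-r_{b+1}$, the solution $\psi$ decays exponentially. Hence $H$ has pure point spectrum in $J$, in each of the cases (A), (B) and (C). The set $Z$ does not depend on $J$, and $\cE_-\cup\cE_0$ is a countable union of such intervals. Thus cases (A) and (B) prove the theorem.
\end{proof}

\section{Proof of Theorems~\ref{Th1} and~\ref{Th2}}\label{sec_12}

Let $d=1$. The part of the spectrum with $|E|>2-\lambda$ differs from $\cE$ by a finite set, and $\cE_0$ is empty if $\lambda\le2$. So both assertions on pure point spectrum were proved in Section~\ref{sec_3}.

It remains to prove \eqref{eq_rate} for an eigenfunction $\psi$ with eigenvalue $E\in J$. Clearly $\gamma(E)>0$. As $V$ is even, we may let $n\to+\infty$. Put
\[
g(n)=\arcosh\max\bigl(1,|V(n)-E|/2\bigr).
\]

\subsection{Lower bound for the eigenfunctions}

The transfer matrix $\Phi_n$ from $(\psi(1),\psi(0))$ to $(\psi(n+1),\psi(n))$ is the product of the matrices $Q(V(m)-E)$, $1\le m\le n$, where
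\[
Q(z)=\begin{pmatrix}z&-1\\1&0\end{pmatrix}.
\]
Fix $L$ and split the product into blocks of length $L$. Since $V(m+1)-V(m)\to0$, the block starting at $m$ equals $Q(V(m)-E)^L+o(1)$. By Fej\'er's theorem,
\[
\limsup_{n\to\infty}\frac1n\log\norm{\Phi_n}\le\frac1{2\pi}\int_0^{2\pi}\frac1L\log\norm{Q(\lambda\cos t-E)^L}\,dt .
\]
By the spectral radius formula and bounded convergence, the right-hand side tends to $\gamma(E)$ as $L\to\infty$. Since $\norm{\Phi_n^{-1}}=\norm{\Phi_n}$, the lower limit in \eqref{eq_rate} is at least $-\gamma(E)$.

\subsection{Upper bound for the eigenfunctions}

We refine \eqref{eq_decay} by using the whole of each barrier. Fix $0<\kappa<\min(\delta,1/4)$ and let $j$ be large. Let $B_j=[x_j,y_j]$ be the maximal interval of integers around $r_j$ on which $|V-E|\ge2+\kappa$. These intervals are disjoint, they contain every large $n$ with $|V(n)-E|\ge2+\kappa$, and they are separated by the non-empty intervals $A_j=(y_j,x_{j+1})$. Put
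\[
\Gamma_j=\sum_{n\in B_j}g(n)\asymp r_j^{1-\nu},\qquad\mu_j=\norm{\psi\one_{A_j}} .
\]

We use the following maximum principle. Suppose that $(H-E)f=0$ on $B_j$, that
\[
F(n-1)+F(n+1)\le|V(n)-E|\,F(n)\qquad(n\in B_j),
\]
and that $|f|\le F$ at $x_j-1$ and $y_j+1$. Then $|f|\le F$ on $B_j$. Indeed, a positive maximum $M$ of $|f|-F$ would satisfy $(2+\kappa)M\le2M$. In particular the Dirichlet problem on $B_j$ is uniquely solvable.

On $B_j$ we have $|V-E|=2\cosh g$ with $g\gg_\kappa1$, and $g(n+1)-g(n)\to0$. So for large $j$ we may take for $F$ any non-negative multiple of one of the functions
\[
1,\qquad\exp\Bigl(-(1-\kappa)\sum_{x_j\le m\le n}g(m)\Bigr),\qquad\exp\Bigl(-(1-\kappa)\sum_{n\le m\le y_j}g(m)\Bigr).
\]

On $[x_j-1,y_j+1]$ write $\psi=f_j^-+f_j^+$, where both terms solve the equation on $B_j$ and $f_j^-(y_j+1)=f_j^+(x_j-1)=0$. Define a vector $u$, supported in the positive half of $S_j$, by
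\[
u=f_j^+\ \text{ on }B_j\cap S_j,\qquad u=\psi\ \text{ on }A_j,\qquad u=f_{j+1}^-\ \text{ on }B_{j+1}\cap S_j .
\]
Then $(H-E)u$ vanishes except next to $r_j$ and $r_{j+1}$ and at the two end points of $A_j$. Next to $r_j$ and $r_{j+1}$ it is $O(\exp(-cr_j^{1-\nu})\mu_j)$, by \eqref{eq_barrier} and the maximum principle. At the end points of $A_j$ its absolute values are
\[
|f_j^-(y_j)|\le e^{-(1-\kappa)\Gamma_j}\mu_{j-1},\qquad|f_{j+1}^+(x_{j+1})|\le e^{-(1-\kappa)\Gamma_{j+1}}\mu_{j+1}.
\]
On the other hand, large $j$ are not resonant, so that $\norm{(H-E)u}\ge\eta(r_j)\mu_j$. Therefore
\[
\mu_j\le\max\bigl(e^{-(1-2\kappa)\Gamma_j}\mu_{j-1},\tfrac12\mu_{j+1}\bigr)
\]
for large $j$, and \eqref{eq_dich} gives $\mu_j\le e^{-(1-2\kappa)\Gamma_j}\mu_{j-1}$.

By Fej\'er's theorem, $\sum_{i\le j}\Gamma_i=(\gamma_\kappa+o(1))r_j$, where $\gamma_\kappa$ is the integral defining $\gamma(E)$, restricted to $|E-\lambda\cos t|\ge2+\kappa$. On $B_j\cup A_j$ we have $|\psi|\le\max(\mu_{j-1},\mu_j)$. Hence the upper limit in \eqref{eq_rate} is at most $-(1-2\kappa)\gamma_\kappa$. Letting $\kappa\to0$ completes the proof of both theorems.

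\section{Proof of Theorem~\ref{Th4}}\label{sec_4}

We return to the setting of Section~\ref{sec_3}, and we keep the indices $a(\psi)$ and $b(\psi)$ defined there. The point is to show that an eigenfunction with a distant resonance is very small near the origin.

\begin{lemma}\label{le_core}
The index $b(\psi)$ is bounded on the set of eigenfunctions $\psi$ with eigenvalue in $J$ and $a(\psi)=j_0$.
\end{lemma}

\begin{proof}
By \eqref{eq_limit} with $j=j_0$, the numbers $v_\infty(\psi)$ are bounded on this set. In cases (A) and (B) the assertion thus follows from \eqref{eq_match}.

In case (C), suppose that $\psi_k$ are such eigenfunctions, with eigenvalues $E_k$, and that $R_k=r_{b(\psi_k)}\to\infty$. By \eqref{eq_match},
\begin{equation}\label{eq_small}
|v_\infty(\psi_k)|\asymp R_k^{-\nu},
\end{equation}
and every $j\ge j_0$ that is resonant for $E_k$ satisfies $r_j\asymp R_k$. Let $s_k$ be the largest $j$ with $r_j\le R_k^{(1+\nu)/2}$. For large $k$, no $j\in[j_0,s_k]$ is resonant. As all $j\ge j_0$ are calm, \eqref{eq_nonres} shows that $\psi_k$ satisfies
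\[
m_j\le\varepsilon_j^{7/8}(\varepsilon_j\varepsilon_{j+1})^{-1/4}M_j\le\varepsilon_j^{1/4}M_j\qquad(j_0\le j\le s_k).
\]
Normalize $\psi_k$ by $M_{j_0}=1$. Since $M_{j+1}^2=M_j^2+m_j^2$, we get $M_j\ll1$ and $m_j\ll\varepsilon_j^{1/4}$ in this range.

Along a subsequence, therefore, $E_k\to E\in J$, and $\psi_k$ converges pointwise to an eigenfunction $\psi\neq0$ with eigenvalue $E$. Both $\psi_k^{[s_k]}$ and $\psi^{[s_k]}$ converge to $\psi/\norm\psi$ in $\ell^2$, so their inner product tends to $1$. By \eqref{eq_trunc} and the symmetry of $H$, this forces $|E_k-E|\ll\varepsilon_{s_k}^{3/4}$. Hence both vectors are $s_k$-quasimodes at the same energy $E$. Proposition~\ref{pr_same} and \eqref{eq_limit} now give
\[
v_\infty(\psi_k)=v_\infty(\psi)+O(1/r_{s_k})=v_\infty(\psi)+o(R_k^{-\nu}).
\]
Letting $k\to\infty$ and using \eqref{eq_small}, we see that $v_\infty(\psi)=0$. But then $v_\infty(\psi_k)=o(R_k^{-\nu})$, which contradicts \eqref{eq_small}.
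\end{proof}

\begin{lemma}\label{le_origin}
There is $c>0$ with the following property. Let $n_0\in\Z^d$, and let $\psi$ be an eigenfunction with eigenvalue in $J$ and $\norm\psi=1$. If $b=b(\psi)$ is large enough in terms of $n_0$, then $|\psi(n_0)|\le\exp(-r_b^c)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le_core} we have $a=a(\psi)>j_0$. So $a$ is calm and $a-1$ is not, which gives
\[
M_{a-1}\le\varepsilon_{a-1}^{1/4}M_a,\qquad m_{a-1}\ge\tfrac12M_a>0,\qquad\max(m_{a-2},m_{a-1},m_a)\le\varepsilon_a^{-1/4}M_a .
\]
By \eqref{eq_shell}, the unit vector $u=\psi\one_{S_{a-1}}/m_{a-1}$ satisfies
\[
\norm{(H-E)u}\le8\varepsilon_{a-1}\varepsilon_a^{-1/4}\le\eta(r_{a-1}).
\]
Thus $a-1$ is resonant, and $b\ge a-1$. From \eqref{eq_match} we get $\omega(r_b)\asymp\omega(r_{a-1})$, and in all three cases this implies $r_b\le r_{a-1}^C$. For large $b$ we therefore have $|n_0|<r_{a-1}$, and
\[
|\psi(n_0)|\le M_{a-1}\le\varepsilon_{a-1}^{1/4}\le\exp(-r_b^c).\qedhere
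\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th4}]
Let $(\psi_k)$ be an orthonormal basis of the range of $\one_J(H)$ consisting of real eigenfunctions. It suffices to show that
\begin{equation}\label{eq_sum}
\sum_k|\psi_k(n_0)|\,\norm{\,|n|^q\psi_k}<\infty
\end{equation}
for every $n_0$. A compact subset of $\cE$ is covered by finitely many compact intervals in $\cE$, so we may assume that we are in one of the cases (A), (B), (C).

If $b(\psi_k)=b$, then \eqref{eq_decay} gives $m_j\le\varepsilon_j^{7/8}$ for $j>b$. Hence $\norm{\,|n|^q\psi_k}\ll_qr_b^q$, and at least half of $\norm{\psi_k}^2$ lies in $\{|n|<r_{b+1}\}$. By Bessel's inequality there are $O(r_b^d)$ such $k$. By Lemma~\ref{le_origin}, the series \eqref{eq_sum} is, apart from finitely many terms,
\[
\ll_q\sum_br_b^{d+q}\exp(-r_b^c)<\infty .\qedhere
\]
\end{proof}

\end{document}
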